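# Sketching Arbitrary Metrics via Random Walks

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine which metric spaces admit distance sketches of constant size and constant approximation. For any fixed $0<p<1/2$, they are exactly the spaces that embed into $\ell_p$ with constant distortion. This answers a 2006 question of Guha and Indyk (Problem 5 in `http://sublinear.info`), which had been settled for normed spaces. By a theorem of Khot and Naor, the statement is false for $1/2<p<1$.

The characterization is quantitative and allows interaction. If two players can $D$-approximate distances in a metric space by exchanging $s$ bits, then the space embeds into $\ell_{1/2-\epsilon}$ with distortion $O(sD/\epsilon)$. If they exchange $s$ qubits, the distortion is $O(s^2D/\epsilon)$. Both exponents of $s$ are optimal.

We also find the space-approximation tradeoff common to all metrics. Relaxing the approximation by a factor $K$ always shrinks a one-way message from $s$ to $O(s/K+1)$ bits, and a sketch from $s$ to $\min\{s,2^{O(s/K+1)}\}$ bits. Both bounds are tight.

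## 1 Introduction

A *sketch* for a metric space $(X,d)$ is a short random summary of a point, such that the summaries of $x$ and $y$ reveal whether $d(x,y)\le r$ or $d(x,y)>Dr$. Sketches are basic to streaming algorithms and similarity search. Indyk [Ind06] showed that $\ell_p$, for $0<p\le2$, has sketches whose size and approximation $D$ are both constant. The same then holds for every metric that embeds into such an $\ell_p$ with constant distortion. Guha and Indyk asked for a characterization of all sketchable metrics [sub06, Problem 5]; we follow the formulation in [AKR15].

The main progress has been on norms. Andoni, Krauthgamer and Razenshteyn [AKR15] proved that a norm is sketchable if and only if it embeds into $\ell_{1-\epsilon}$, and raised the question of whether this extends to general metrics. Błasiok, Braverman, Chestnut, Krauthgamer and Yang [BBCKY17] determined the streaming complexity of every symmetric norm $l$, up to polylogarithmic factors, through its maximum modulus of concentration $\mathrm{mmc}(l)$. For general metrics the news was negative: Khot and Naor [KN19] found sketchable metrics whose distortion into $\ell_p$ is unbounded for every $1/2<p<1$. To our knowledge, no characterization has been found since.

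The difficulty is that both proofs for norms add vectors. They combine many small instances into one large instance and then apply a direct-sum bound from communication complexity. A metric space has no addition.

We use a reversible random walk in its place, and show that one parameter governs every metric. Call $k:X\times X\to\mathbb R$ a *Euclidean kernel* if $k(x,y)=\|f(x)-f(y)\|_2^2$ for some $f:X\to\ell_2$. The *threshold distortion* $\tau(X)$ is the least $\tau$ such that for every $r>0$ some Euclidean kernel $k$ satisfies

$$
k(x,y)\le \tau\,\frac{d(x,y)}{r}\ \text{ for all } x,y,\qquad\text{and}\qquad k(x,y)\ge1\ \text{ whenever } d(x,y)>r. \tag{1}
$$

For example, $\tau=1$ for subsets of $\ell_1$, and $\tau=\Theta(\log n)$ for a bounded-degree expander on $n$ vertices. For a symmetric norm, $\tau$ equals $\mathrm{mmc}$ up to polylogarithmic factors. Unlike $\mathrm{mmc}$, it makes no reference to coordinates.

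### 1.1 Our Results

Let $S(X,D)$ be the sketch size needed for approximation $D$ at every threshold. Let $R^\to(X,D)$, $R(X,D)$ and $Q(X,D)$ be the corresponding costs of one-way, interactive and quantum protocols. Let $c_p(X)$ be the least distortion of an embedding of $X$ into $\ell_p$. Section 2 gives the definitions.

**Theorem 1.1** (Main Theorem). *For every finite metric space $X$ and every $0<p<1/2$, the quantities*

$$
\inf_{D\ge1} D\cdot S(X,D),\qquad \inf_{D\ge1} D\cdot R(X,D),\qquad \tau(X),\qquad c_p(X)
$$

*agree up to factors that depend only on $p$. In particular, a family of metric spaces has sketches of constant size and approximation if and only if it embeds into $\ell_p$ with bounded distortion.*

The examples of [KN19] show that $1/2$ cannot be replaced by a larger number. The theorem is a consequence of the following two bounds.

**Theorem 1.2** (Upper Bound). *Every finite metric space $X$ has $S(X,10\tau(X))=O(1)$, and $c_{1/2-\epsilon}(X)=O(\tau(X)/\epsilon)$ for all $0<\epsilon\le1/4$.*

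**Theorem 1.3** (Lower Bound). *For every finite metric space $X$ and every $D\ge1$,*

$$
R(X,D)=\Omega\big(\tau(X)/D\big)\qquad\text{and}\qquad Q(X,D)=\Omega\big(\sqrt{\tau(X)/D}\big).
$$

Thus any $s$-bit protocol with approximation $D$ can be replaced by an $O(1)$-bit sketch with approximation $O(sD)$. At constant cost and constant approximation, neither interaction nor entanglement enlarges the class of tractable metrics.

For symmetric norms, [BBCKY17] proved a quadratic tradeoff between space and approximation, and proposed studying such tradeoffs in other spaces. The next two theorems identify what holds in every metric.

**Theorem 1.4** (Tradeoff). *For every finite metric space $X$ and all $D,K\ge1$,*

$$
R^\to(X,KD)=O\Big(\frac{R^\to(X,D)}{K}+1\Big),\qquad S(X,KD)\le\min\big\{S(X,D),\ 2^{O(S(X,D)/K+1)}\big\}.
$$

Every $n$-point metric has $S(X,1)\le\lceil\log n\rceil$, so the following bounds match.

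**Theorem 1.5.** *A 3-regular expander $X$ on $n$ vertices has $R^\to(X,K)=\Theta(\log(n)/K+1)$ for all $K\ge1$, and the same holds for $R(X,K)$. For every $n$ and $K\ge 1$ there is an $n$-point metric $X$ with $S(X,K)=\Omega(\min\{\log n,\ n^{1/(2K)}\})$.*

**Applications and Examples.** Section 6 shows that the quantum bound is tight up to a logarithmic factor, and compares $\tau$ with $\mathrm{mmc}$. It also converts multi-pass streaming algorithms for translation-invariant metrics into linear sketches with $O(1)$ counters. Finally, every sketchable metric has locality-sensitive hash functions, and the best product of size and approximation can be estimated within a constant factor in polynomial time.

### 1.2 Overview of Techniques

**Upper Bound.** This direction uses standard tools. Random hyperplanes turn a kernel satisfying (1) into a sketch. Summing the kernels over all scales embeds $(X,d^p)$ into Hilbert space, and a decomposition into cuts then embeds $(X,d)$ into $\ell_p$.

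**Lower Bound.** If $\tau(X)$ is large, duality gives a Poincaré inequality, whose edge weights define a reversible walk $Z_0,\dots,Z_T$. We run the protocol on the endpoints $(Z_0,Z_T)$. The key fact is that, summed over all steps, the information the transcript carries about one end of a step given the other end is $O(s)$. The rectangle property makes this sum telescope, however many rounds there are.

Now map each point $x$ to the square root of the distribution of the transcript given $Z_i=x$. For a typical $i$, this map changes little along a step of the walk. It also separates far points, because the protocol is correct. These two properties violate the Poincaré inequality unless $s$ is large.

Quantum protocols have no transcript. There we let the walk also make long jumps at rate $z$, and study the acceptance probability as a function of $z$. The Poincaré inequality bounds this function on a large complex disc, so it is close to a polynomial of degree $O(s)$. Markov's inequality for polynomials completes the proof.

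**Optimal Tradeoff.** Alice walks about $K$ steps before computing her message. The same telescoping sum shows that a nearby Bob then lacks only $O(s/K)$ bits of information about the message, so it can be compressed. If Bob cannot decode, he declares the points far.

### 1.3 Related Work

The closest result is [AKR15], which gives a linear embedding into $\ell_{1-\epsilon}$ with distortion $O(sD/\epsilon)$ when $X$ is normed. Its proof turns a protocol for $X$ into one for an $\ell_\infty$-product of copies of $X$, and this step needs a norm. It then applies the lower bound of Andoni, Jayram and Pătraşcu [AJP10] for such products. We share with these papers the duality with Poincaré inequalities. The use of Hellinger distance and the cut-and-paste identity comes from [BJKS04]. Outside normed spaces, a characterization was known for distances that decompose over coordinates [GIM08], and sketchability of graph classes was studied in [EHK22].

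Several other ingredients have precedents. Maps like those in (1) appear as threshold embeddings in [DLP13], and summing them over scales is Assouad's method [Ass83]. Random noise supplies the hard distributions for edit distance in [AK10]. Entropy increments control the regularity of random walks in [BDKY15]. Our compression step is a version of that of Braverman and Rao [BR14], and our quantum argument follows the polynomial method [NS94, Raz03].

## 2 Preliminaries

Metric spaces are finite and have at least two points, except in Section 6.2. Implied constants are absolute unless stated otherwise, and $\log$ is base 2. For $p>0$, the distortion $c_p(X)$ is the infimum of all $c$ for which some $G:X\to\ell_p$ satisfies $d(x,y)\le\|G(x)-G(y)\|_p\le c\,d(x,y)$.

Alice holds $x\in X$, Bob holds $y\in X$, and they share random coins. A protocol *separates* $(a,b)$ if it accepts with probability at least $2/3$ when $d(x,y)\le a$, and rejects with probability at least $2/3$ when $d(x,y)>b$. We consider four models.

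- In a *sketch* ($S$), both players apply the same random map $X\to\{0,1\}^s$. A referee decides from the two values and the coins.
- In a *one-way protocol* ($R^\to$), Alice sends $s$ bits and Bob decides.
- In an *interactive protocol* ($R$), the players exchange $s$ bits, which together with the coins determine the answer.
- In a *quantum protocol* ($Q$), they exchange $s$ qubits and may share entanglement.

In each model, the cost of $(X,D)$ is the least $s\ge1$ that suffices to separate $(r,Dr)$ for every $r>0$. Clearly $R\le R^\to+1$ and $R^\to\le S$. Repetition reduces the error to any positive constant at a constant-factor cost.

**Fact 2.1** (see [Sch38, DL97]). *On a finite set:*

1. *The Euclidean kernels form a closed convex cone.*
2. *If $k$ is a Euclidean kernel, there are unit vectors $\phi(x)$ with $\langle\phi(x),\phi(y)\rangle=e^{-k(x,y)}$. In particular, $1-e^{-k}$ is a Euclidean kernel.*
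3. *For $0<p\le2$ and any map $G$ into $\ell_p$, the function $\|G(x)-G(y)\|_p^p$ is a Euclidean kernel.*
4. *If $k$ is a Euclidean kernel, then $\sqrt{k(x,y)}=\sum_{A}w_A|1_A(x)-1_A(y)|$, where $A$ ranges over subsets and $w_A\ge0$.*

We write $\mathrm{KL}$ for relative entropy with natural logarithms. By Jensen's inequality, any two distributions satisfy

$$
\|\sqrt\alpha-\sqrt{\alpha'}\|_2^2\le \mathrm{KL}(\alpha\,\|\,\alpha'). \tag{2}
$$

## 3 Sketches and Embeddings from Kernels

This section proves Theorem 1.2.

**Lemma 3.1.** *Suppose a Euclidean kernel $k$ is at most $1/10$ when $d\le a$, and at least $1$ when $d>b$. Then an $O(1)$-bit sketch separates $(a,b)$.*

*Proof.* Take $\phi$ from Fact 2.1 and a standard Gaussian vector $g$. The signs of $\langle g,\phi(x)\rangle$ and $\langle g,\phi(y)\rangle$ differ with probability $\arccos(e^{-k(x,y)})/\pi$, as in [Cha02]. This is below $0.15$ in the first case and above $0.37$ in the second. A constant number of independent signs distinguishes the two. □

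**Lemma 3.2.** *For $0<p<1/2$ we have $c_p(X)\le\big(\frac{4}{p(1-2p)}\big)^{1/(2p)}\,\tau(X)$.*

*Proof.* Write $\tau=\tau(X)$. Let $k_j$ satisfy (1) with $r=2^j$, and put

$$
k=\sum_{j\in\mathbb Z}2^{2pj}\,(1-e^{-k_j}).
$$

Fix two points at distance $d>0$. The term with $d/2\le2^j<d$ is at least $d^{2p}/4$. For an upper bound, use $1-e^{-k_j}\le\min\{1,\tau d/2^j\}$ and split the sum at $2^j=\tau d$. Since $1-2^{-u}\ge u/2$ for $u\in[0,1]$,

$$
k\le(\tau d)^{2p}\Big(\frac1{1-2^{-2p}}+\frac1{1-2^{-(1-2p)}}\Big)\le\frac{(\tau d)^{2p}}{p(1-2p)}.
$$

By Fact 2.1, $k$ is a Euclidean kernel. Take the weights $w_A$ for $\sqrt k$ and define $G(x)=(w_A^{1/p}1_A(x))_A$. Then $\|G(x)-G(y)\|_p=k(x,y)^{1/(2p)}$, and rescaling $G$ gives the claim. □

*Proof of Theorem 1.2.* A kernel satisfying (1) meets the hypothesis of Lemma 3.1 with $(a,b)=(r/(10\tau),r)$. For $p=1/2-\epsilon$ with $\epsilon\le1/4$, the factor in Lemma 3.2 is at most $(8/\epsilon)^{1+4\epsilon}=O(1/\epsilon)$. □

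## 4 Lower Bound

We now prove Theorem 1.3, and then deduce the Main Theorem.

### 4.1 A Poincaré Inequality

A distribution on ordered pairs is *symmetric* if swapping the two entries preserves it.

**Lemma 4.1.** *Let $0<\tau<\tau(X)$. There are $r>0$, a symmetric distribution $\mu$ on pairs of distinct points, and a symmetric distribution $\nu$ on pairs at distance greater than $r$, such that every Euclidean kernel $k$ satisfies*

$$
\mathbb E_\nu\,k\ \le\ \frac r\tau\ \mathbb E_\mu\,\frac kd. \tag{3}
$$

*Proof.* Choose $r$ for which (1) has no solution. Some pair has distance greater than $r$, since otherwise $k=0$ is a solution. Consider the following zero-sum game. The maximizer chooses $k$ from the compact convex set of Euclidean kernels whose entries sum to 1. The minimizer chooses a pair $e$ of distinct points and a pair $e'$ with $d(e')>r$. The payoff is $k(e')-\frac r\tau\,\frac{k(e)}{d(e)}$.

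If the value were nonnegative, some $k$ would satisfy

$$
\min_{e'}k(e')\ge\frac r\tau\max_e\frac{k(e)}{d(e)}>0.
$$

Dividing $k$ by the left-hand side would solve (1). So the value is negative. By the minimax theorem, the minimizer has a mixed strategy with negative expected payoff against every $k$. Its two marginals, symmetrized, satisfy (3). □

### 4.2 Information Along a Walk

Fix the coins $W=w$ of an $s$-bit protocol. Its transcripts partition $X\times X$ into at most $2^s$ rectangles. An *outcome* $\omega$ consists of $w$ and one rectangle $U_\omega\times V_\omega$ of this partition. Put $\lambda(\omega)=\Pr[W=w]$. We may assume that $W$ takes finitely many values, because $X$ is finite.

Let $P$ be a Markov kernel on $X$ that is reversible with respect to a distribution $\pi$, and let $T\ge1$. For $0\le i\le T$ define

$$
a_i(\omega,x)=P^i(x,U_\omega),\qquad b_i(\omega,y)=P^{T-i}(y,V_\omega).
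$$

These give two families of distributions on outcomes:

$$
\Pi_i(x,y)=\lambda\cdot a_i(\cdot,x)\cdot b_i(\cdot,y),\qquad \Pi_i'(x,y)=\lambda\cdot a_i(\cdot,x)\cdot b_{i+1}(\cdot,y)\quad(i<T).
$$

Thus $\Pi_i(x,y)$ is the law of the outcome when Alice first walks $i$ steps from $x$, and Bob independently walks $T-i$ steps from $y$. In $\Pi_i'$, Bob walks one step fewer. We abbreviate $\Pi_i(x)=\Pi_i(x,x)$.

**Lemma 4.2** (Path Lemma). *Let $Z_0,\dots,Z_T$ be the walk with kernel $P$ and $Z_0\sim\pi$. Then*

$$
\sum_{i<T}\mathbb E\,\mathrm{KL}\big(\Pi_i'(Z_i,Z_{i+1})\,\|\,\Pi_{i+1}(Z_{i+1})\big)\le s
\quad\text{and}\quad
\sum_{i<T}\mathbb E\,\mathrm{KL}\big(\Pi_i'(Z_i,Z_{i+1})\,\|\,\Pi_i(Z_i)\big)\le s.
$$

*Proof.* Let $\Omega$ be the outcome on input $(Z_0,Z_T)$. Condition on $(Z_i,Z_{i+1})$. By the Markov property and reversibility, $Z_0$ and $Z_T$ are then independent, with laws $P^i(Z_i,\cdot)$ and $P^{T-i-1}(Z_{i+1},\cdot)$. So the conditional law of $\Omega$ is $\Pi_i'(Z_i,Z_{i+1})$.

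In the likelihood ratio of the first sum, the factors $\lambda$ and $b_{i+1}$ cancel. Hence the $i$-th term equals

$$
\mathbb E\ln a_i(\Omega,Z_i)-\mathbb E\ln a_{i+1}(\Omega,Z_{i+1}),
$$

where all the arguments of the logarithms are positive almost surely. Since $a_0(\Omega,Z_0)=1$, the sum telescopes to $\mathbb E\ln(1/a_T(\Omega,Z_T))$. Given $W$ and $Z_T$, an outcome $\omega$ with coins $W$ and $Z_T\in V_\omega$ occurs with probability $a_T(\omega,Z_T)$. The sum is therefore the conditional entropy $H(\Omega\mid W,Z_T)\le s\ln2$.

In the second sum, $\lambda$ and $a_i$ cancel. It telescopes to $\mathbb E\ln(1/b_0(\Omega,Z_0))=H(\Omega\mid W,Z_0)\le s\ln 2$. □

**Corollary 4.3.** *Suppose $P(x,x)\ge1/2$ for all $x$, and let $f_i(x)=\sqrt{\Pi_i(x)}$. Then*

$$
\sum_{i<T}\mathbb E\|f_i(Z_i)-f_i(Z_{i+1})\|_2^2\le24s.
$$

*Proof.* Let $\Delta_i=\mathbb E\|f_i(Z_i)-f_{i+1}(Z_{i+1})\|_2^2$. Compare both vectors with $\sqrt{\Pi_i'(Z_i,Z_{i+1})}$. By (2) and Lemma 4.2, $\sum_i\Delta_i\le4s$. Restricting the expectation to the event $Z_i=Z_{i+1}$ gives

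$$
\mathbb E_{x\sim\pi}\|f_i(x)-f_{i+1}(x)\|_2^2\le2\Delta_i.
$$

Since $Z_{i+1}\sim\pi$, the $i$-th term in the statement is at most $2\Delta_i+2\cdot2\Delta_i=6\Delta_i$. □

### 4.3 Interactive Protocols

The following setup serves both this subsection and the next. Fix $0<\tau<\tau(X)$, and take $r,\mu,\nu$ from Lemma 4.1. Set

$$
\delta=\frac r{2D},\qquad t=\frac\delta{100}.
$$

Since $D\delta\le r-\delta$, a protocol that separates $(\delta,D\delta)$ also separates $(\delta,r-\delta)$. Let $\nu_1$ be the marginal of $\nu$, and let $\pi$ be the average of $\nu_1$ and the uniform distribution on $X$. For $x\ne y$ define the *rate*

$$
\rho(x,y)=\frac{\mu(x,y)}{\pi(x)\,d(x,y)}.
$$

The product $\pi(x)\rho(x,y)$ is symmetric, and $\sum_{x\ne y}\pi(x)\rho(x,y)d(x,y)=1$.

*Proof of Theorem 1.3, first bound.* Take a protocol of cost $s=R(X,D)$ that separates $(\delta,r-\delta)$. Put $P(x,y)=(t/T)\rho(x,y)$ for $y\ne x$, and place the remaining mass on $x$. Choose $T$ so large that $P(x,x)\ge1/2$ for all $x$. This kernel is reversible with respect to $\pi$. Define the Euclidean kernel

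$$
k(x,y)=\frac1T\sum_{i<T}\|f_i(x)-f_i(y)\|_2^2 .
$$

We estimate the two sides of (3).

For $x\neq y$, the pair $(Z_i,Z_{i+1})$ equals $(x,y)$ with probability $(t/T)\mu(x,y)/d(x,y)$. Corollary 4.3 therefore says that

$$
\mathbb E_\mu\frac kd\le\frac{24s}t=\frac{4800\,sD}r. \tag{4}
$$

Next, let $\beta(x)$ be the probability that a $T$-step walk from $x$ has total length greater than $\delta/2$. The stationary walk has expected total length $t$. Since $\nu_1\le2\pi$, Markov's inequality gives

$$
\mathbb E_{\nu_1}\beta\le2\cdot\frac{t}{\delta/2}=0.04. \tag{5}
$$

Fix $i$ and a pair $u,v$ with $d(u,v)>r$. Two walks of length at most $\delta/2$ from the same point end within distance $\delta$ of each other. So $\Pi_i(u)$ gives mass at most $1/3+2\beta(u)$ to rejecting outcomes, and likewise for $v$. Two such walks from $u$ and from $v$ end more than $r-\delta$ apart. So each of $\Pi_i(u,v)$ and $\Pi_i(v,u)$ gives mass at most $1/3+\beta(u)+\beta(v)$ to accepting outcomes.

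By definition, $\Pi_i(u)\Pi_i(v)=\Pi_i(u,v)\Pi_i(v,u)$ at every outcome. The inequality of arithmetic and geometric means now yields

$$
\langle f_i(u),f_i(v)\rangle=\sum_{\text{rejecting}}\sqrt{\Pi_i(u)\Pi_i(v)}+\sum_{\text{accepting}}\sqrt{\Pi_i(u,v)\Pi_i(v,u)}\ \le\ \frac23+2\beta(u)+2\beta(v).
$$

The $f_i$ are unit vectors, so (5) implies $\mathbb E_\nu k\ge2-2(2/3+0.16)>1/3$. Substituting this and (4) into (3) gives $\tau\le14400\,sD$. Finally, let $\tau$ increase to $\tau(X)$. □

### 4.4 Quantum Protocols

We need two published facts.

**Fact 4.4** ([LS09]). *Let $M(x,y)$ be the acceptance probability of an $s$-qubit protocol with shared entanglement. Then $M(x,y)=\sum_j u_j(x)v_j(y)$ for real functions satisfying $\sum_ju_j(x)^2\le2^m$ and $\sum_jv_j(y)^2\le2^m$, where $m=O(s)$ is a positive integer.*

**Fact 4.5** (Markov's polynomial inequality, see [NS94]). *If a real polynomial of degree at most $m$ has absolute value at most $B$ on an interval of length $h$, then its derivative has absolute value at most $2m^2B/h$ there.*

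*Proof of Theorem 1.3, second bound.* Keep the setup of Section 4.3. Let $M$ come from a protocol of cost $Q(X,D)$ that separates $(\delta,r-\delta)$. Define two self-adjoint operators on the complex space $L_2(\pi)$ by

$$
L_\mu g(x)=\sum_{y\ne x}\rho(x,y)\,(g(x)-g(y)),\qquad L_\nu g(x)=\sum_y\frac{\nu(x,y)}{\pi(x)}\,(g(x)-g(y)).
$$

Inequality (3), applied to $k=|g(x)-g(y)|^2$, says that $0\preceq L_\nu\preceq(r/\tau)L_\mu$. Consider the entire function

$$
\Phi(z)=\sum_{x,y}\pi(x)\,H_z(x,y)\,M(x,y),\qquad H_z=\exp(-tL_\mu-zL_\nu).
$$

We establish three properties of $\Phi$.

First, for real $z\ge0$ the matrix $H_z$ is stochastic, so $0\le\Phi(z)\le1$.

Second, let $h=t\tau/r=\tau/(200D)$, and let $z$ be complex with $|z|\le h$. The operator $N=tL_\mu+zL_\nu$ satisfies $\mathrm{Re}\langle g,Ng\rangle_\pi\ge0$ for all $g$. Thus $\|e^{-\theta N}g\|$ is nonincreasing in $\theta$, and $\|H_z\|\le1$. By Fact 4.4 and Cauchy–Schwarz,

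$$
|\Phi(z)|=\Big|\sum_j\langle u_j,H_zv_j\rangle_\pi\Big|\le2^m .
$$

Third, we claim that $|\Phi'(0)|\ge1/6$. Consider the continuous-time walk with jump rates $\rho$, whose kernel at time $\theta$ is $e^{-\theta L_\mu}$. Let $M_\theta(u,v)$ be the expectation of $M(x,y)$, where $x$ is reached from $u$ in time $\theta t$, and $y$ is reached independently from $v$ in time $(1-\theta)t$. Duhamel's formula reads

$$
\frac{d}{dz}H_z\Big|_{z=0}=-\int_0^1e^{-\theta tL_\mu}\,L_\nu\,e^{-(1-\theta)tL_\mu}\,d\theta .
$$

Together with reversibility, it gives

$$
-\Phi'(0)=\int_0^1\mathbb E_{(u,v)\sim\nu}\big[M_\theta(u,u)-M_\theta(u,v)\big]\,d\theta .
$$

Now let $\beta(x)$ be the probability that this walk, started at $x$, has length greater than $\delta/2$ by time $t$. Its stationary expected length is $t$, so (5) holds again. As before, $M_\theta(u,u)\ge2/3-2\beta(u)$ and $M_\theta(u,v)\le1/3+\beta(u)+\beta(v)$. Hence $-\Phi'(0)\ge1/3-0.16>1/6$, as claimed.

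To finish, apply Cauchy's estimates on the disc of radius $h$. On $[0,h/2]$, the degree-$m$ Taylor polynomial of $\Phi$ differs from $\Phi$ by at most $\sum_{j>m}2^m2^{-j}=1$. It therefore has absolute value at most 2 there. Fact 4.5 gives $1/6\le8m^2/h$, that is, $\tau\le9600\,m^2D$. Let $\tau$ increase to $\tau(X)$. □

### 4.5 Putting It Together

*Proof of Theorem 1.1.* Theorem 1.3, the inequality $R\le S+1$, and Lemma 3.2 give

$$
c_p(X)=O_p(\tau(X)),\qquad \tau(X)=O\big(\inf_DD\cdot R(X,D)\big),\qquad \inf_DD\cdot R(X,D)=O\big(\inf_DD\cdot S(X,D)\big).
$$

To close the cycle, let $G:X\to\ell_p$ have distortion $c$. By Fact 2.1, $\|G(x)-G(y)\|_p^p/r^p$ is a Euclidean kernel. It exceeds 1 when $d(x,y)>r$, and is at most $1/10$ when $d(x,y)\le10^{-1/p}r/c$. Lemma 3.1 gives $S(X,10^{1/p}c)=O(1)$. □

## 5 Optimal Space-Approximation Tradeoff

### 5.1 Shortening a Message

*Proof of Theorem 1.4.* For the first bound it suffices to separate $(r,2KDr)$ with $O(R^\to(X,D)/K+1)$ bits, for all $K\ge 1$. Start with a one-way protocol that separates $(Kr,KDr)$ with error $1/20$, using $s=O(R^\to(X,D))$ bits. Let $\mu$ be any distribution on pairs at distance at most $r$. By Yao's minimax principle, it is enough to build a short protocol with error at most $1/3$ on average over $\mu$, and at most $1/3$ on each pair at distance greater than $2KDr$.

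**The walk.** Let $\bar\mu$ be the symmetrization of $\mu$, and let $\pi$ be its marginal. Put $P(x,y)=\bar\mu(x,y)/\pi(x)$ if $\pi(x)>0$, and $P(x,x)=1$ otherwise. Every step has length at most $r$. Let $T=\lfloor K\rfloor$.

Write $\alpha_i^{x,w}$ for the law of Alice's message when the coins are $w$ and her input is drawn from $P^i(x,\cdot)$. Apply Lemma 4.2 to the rectangles determined by her message alone, for which $V_\omega=X$. Since $\mu\le2\bar\mu$, some $i<T$ satisfies

$$
\mathbb E_{(x,y)\sim\mu}\,\mathbb E_w\,\mathrm{KL}\big(\alpha_i^{x,w}\,\|\,\alpha_{i+1}^{y,w}\big)\le2s/T.
$$

Fix this $i$. Alice knows $\alpha=\alpha_i^{x,w}$, and Bob knows $\alpha'=\alpha_{i+1}^{y,w}$.

Let $x'$ be drawn from $P^i(x,\cdot)$. If $d(x,y)\le r$ then $d(x',y)\le Kr$. If $d(x,y)>2KDr$ then $d(x',y)>KDr$. In both cases, the original Bob answers correctly on a message $m\sim\alpha$ with probability at least $19/20$.

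Set $q=\lceil60(s/T+1)\rceil$. For $m\sim\alpha$, the positive part of $\ln(\alpha(m)/\alpha'(m))$ has mean at most $\mathrm{KL}(\alpha\|\alpha')+1$. So, on average over $\mu$ and $w$,

$$
\Pr\big[\alpha(m)>2^q\alpha'(m)\big]\le\frac{2s/T+1}{q\ln2}\le\frac1{20}. \tag{6}
$$

**The protocol.** The players share $3\cdot2^s$ independent uniform triples

$$
(m_j,u_j,h_j)\in\{0,1\}^s\times[0,1]\times\{0,1\}^{q+6}.
$$

Alice finds the first index $j^*$ with $u_{j^*}<\alpha(m_{j^*})$ and sends $h_{j^*}$. If there is none, she sends an arbitrary string. Bob forms the list $J=\{j:u_j<2^q\alpha'(m_j)\}$. He accepts if and only if some $j\in J$ has $h_j$ equal to the received string and the original Bob would accept $m_j$.

**The error.** The index $j^*$ fails to exist with probability at most $e^{-3}<1/20$. Given that it exists, $m_{j^*}\sim\alpha$.

On a pair drawn from $\mu$, Bob accepts unless $j^*$ does not exist, the event in (6) occurs, or the original protocol errs. The total probability is at most $3/20$.

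On a far pair, Bob rejects unless $j^*$ does not exist, the original protocol errs, or some $j\in J\setminus\{j^*\}$ has $h_j=h_{j^*}$. Since $\mathbb E|J|\le3\cdot2^q$, the last event has probability at most $3/64$. The total is again below $1/3$. The message has $q+6=O(s/K+1)$ bits, which proves the first bound.

For the second bound, a one-way protocol with $b$ bits yields a sketch with $b+2^b$ bits. Each point records the message it would send as Alice, and the answer it would give as Bob to every possible message. Combine this with the first bound, the inequality $R^\to\le S$, and monotonicity in the approximation. □

### 5.2 Matching Lower Bounds

*Proof of Theorem 1.5.* We may assume that $n$ is large.

Let $X$ be a 3-regular expander. The spectral gap implies that the average of any Euclidean kernel over all pairs is $O(1)$ times its average over edges. For $r=\log(n/6)$, at least half of all pairs have distance greater than $r$. So (1) forces $1/2\le O(\tau(X)/r)$, and $\tau(X)=\Omega(\log n)$. Theorem 1.3 gives the lower bound. Theorem 1.4, applied to the protocol that sends the name of $x$, gives the upper bound.

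For sketches we use a counting argument. Put

$$
\Delta=\lfloor n^{1/(2K)}/2\rfloor,\qquad b=\big\lfloor\min\{\Delta/16,\ (\log n)/2\}\big\rfloor .
$$

If $b=0$ there is nothing to prove. Otherwise, draw $m=\Delta n$ independent uniform ordered pairs from $[n]^2$, and regard them as undirected edges. Let $d$ be the graph distance, truncated at $K+1$.

The expected number of paths of length $j$ between two given distinct vertices is at most $n^{j-1}(2m/n^2)^j=(2\Delta)^j/n$. Hence the expected fraction of pairs with $d\le K$ is at most $3/\sqrt n$. With probability greater than $1/2$, this fraction is at most $1/12$.

There are at most $2^{bn+4^b}\le2^{m/8}$ deterministic $b$-bit sketches, counting the referee's table. Fix one. By Hoeffding's inequality, its acceptance rate on the $m$ sampled pairs exceeds its rate on all pairs by $1/4$ or more with probability at most $e^{-m/8}$. With probability greater than $1/2$, this happens for none of them.

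Fix a graph with both properties. A $b$-bit sketch separating $(1,K)$ would accept a random sampled pair with probability at least $2/3$, and a uniform pair with probability at most $5/12$. Some fixing of its coins would preserve this gap of $1/4$, a contradiction. Therefore $S(X,K)>b$. □

## 6 Applications & Examples

### 6.1 A Quadratic Quantum Advantage

**Proposition 6.1.** *Let $X=(\{0,1\}^n)^n$, where the distance is the maximum Hamming distance over the $n$ blocks. Then $\tau(X)\ge n/8$ and $Q(X,10)=O(\sqrt n\log n)$.*

*Proof.* Let $z$ flip all the bits of one uniformly random block. Let $z'$ flip, independently in each block with probability $1/2$, one uniformly random bit. If a character $\chi$ involves exactly $j$ blocks, then

$$
1-\mathbb E\chi(z)\le2j/n,\qquad 1-\mathbb E\chi(z')\ge1-e^{-j/n}\ge j/(2n).
$$

By Parseval's identity, $\mathbb E\,k(x,x+z)\le4\,\mathbb E\,k(x,x+z')$ for uniform $x$ and every Euclidean kernel $k$. The two displacements have lengths $n$ and at most 1. So (1) with $r=n/2$ gives $1\le8\tau(X)/n$.

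Hamming distance is a Euclidean kernel. By Lemma 3.1 and repetition, each block has an $O(\log n)$-bit sketch with approximation 10 and error $1/(20n)$. The players fix the coins and search for a block whose two sketches are rejected. Distributed Grover search [BCW98] uses $O(\sqrt n)$ queries, each costing $O(\log n)$ qubits. □

### 6.2 Symmetric Norms

For an infinite metric space, define $\tau$ as the supremum over finite subsets. Let $l$ be a norm on $\mathbb R^n$ that is invariant under permutations and sign changes, with $l(e_i)=1$. Let $\mathfrak b_j$ and $\mathrm M_j$ be its maximum and median on the Euclidean unit sphere of the first $j$ coordinates. Then $\mathrm{mmc}(l)=\max_j\mathfrak b_j/\mathrm M_j$.

**Proposition 6.2.** $\ \Omega(\mathrm{mmc}(l))\le\tau(\mathbb R^n,l)\le\mathrm{mmc}(l)\cdot\mathrm{polylog}(n)$.

*Proof.* Write $\tau=\tau(\mathbb R^n,l)$. For the lower bound, fix $j\ge2$ and put $r=\mathfrak b_j/2$. Take a pointwise limit of the positive definite kernels $e^{-k}$ given by (1) on finite subsets of $\mathbb R^j$. Average the limit over translations with an invariant mean, as in [AMM85]. The result is a real positive definite function $\varphi$ with $\varphi(0)=1$, such that $1-\varphi(z)\le\tau l(z)/r$ everywhere and $\varphi(z)\le1/e$ when $l(z)>r$. By Bochner's theorem, $\varphi(z)=\mathbb E_\xi\cos\langle\xi,z\rangle$ for some random vector $\xi$.

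Let $V$ be a random signed permutation of a Euclidean unit vector attaining $\mathfrak b_j$, and let $G\sim N(0,I/j)$. For fixed $\xi$, put $u=\|\xi\|_2^2/(2j)$. Then

$$
\mathbb E(1-\cos\langle\xi,V\rangle)\le\min\{2,u\}\le4(1-e^{-u})=4\,\mathbb E(1-\cos\langle\xi,G\rangle).
$$

Averaging over $\xi$ gives $1-1/e\le4\tau\,\mathbb E\,l(G)/r$. Since $\mathbb E\,l(G)=O(\mathrm M_j)$ [BBCKY17, Lemma 4.6], we get $\tau=\Omega(\mathfrak b_j/\mathrm M_j)$.

For the upper bound, let $D=\max\{1.1,\mathrm{mmc}(l)\}$. Theorems 1.1 and 1.3 of [BBCKY17] give a $\mathrm{polylog}(n)$-bit turnstile algorithm that, on a polynomially bounded integer vector $v$, returns a value in $[l(v),Dl(v)]$ with probability $0.99$. By homogeneity it suffices to separate $(n,3Dn)$.

The players round their inputs down to integer vectors, which changes the distance by at most $n$. They partition $\mathbb Z^n$ into randomly shifted cubes of side $200n^2$. A near pair is split with probability at most $0.01$. Alice sends a constant-size hash of her cube, and the state of the algorithm after inserting her offset within the cube. Bob subtracts his own offset. He accepts if the hashes agree and the estimate is at most $2Dn$. Theorem 1.3 of the present paper now gives $\tau\le D\cdot\mathrm{polylog}(n)$. □

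### 6.3 Linear Sketches, Hashing and Computation

**Corollary 6.3.** *Let $d$ be a translation-invariant metric on $\mathbb Z_m^n$. Suppose an $h$-pass, $s$-bit turnstile algorithm $D$-approximates $d(v,0)$. Then for every $r$, a constant number of random linear forms modulo $m$ distinguish $d(v,0)\le r$ from $d(v,0)>O(hsD)\cdot r$ with probability $2/3$.*

*Proof.* The algorithm gives a protocol with $O(hs)$ bits, so $\tau=\tau(\mathbb Z_m^n,d)=O(hsD)$. Take $k$ from (1) at scale $10\tau r$, and let $\varphi(v)=\mathbb E_xe^{-k(x,x+v)}$. This function is real and positive definite with $\varphi(0)=1$. Hence $\varphi(v)=\mathbb E\cos(2\pi\langle\xi,v\rangle/m)$ for some random $\xi\in\mathbb Z_m^n$. It is at least $0.9$ when $d(v,0)\le r$, and at most $1/e$ when $d(v,0)>10\tau r$. Averaging over $O(1)$ samples of $\xi$ distinguishes the two cases. □

Sketches also yield locality-sensitive hashing. Let $c\ge2\tau(X)$. The map behind (1) at scale $cr$ sends pairs within distance $r$ to Euclidean distance at most $\sqrt{\tau(X)/c}$. It sends pairs beyond distance $cr$ to Euclidean distance at least 1. Euclidean space has hash families for distance ratio $\gamma$ with exponent arbitrarily close to $\gamma^{-2}$ [AI06]. So every metric with an $s$-bit, $D$-approximate protocol has hash families with exponent $O(sD/c)$. We make no claim about the time needed to evaluate them.

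Finally, (1) is a semidefinite program for each $r$. The supremum over $r$ is approached as $r$ increases to one of the $O(|X|^2)$ distances. Given the distance matrix, one can therefore approximate $\tau(X)$, and construct the sketches of Theorem 1.2, in polynomial time.

## 7 Concluding Remarks

Theorem 1.1 settles the constant-size question and determines the best product of size and approximation. It does not determine $S(X,D)$ for each separate $D$. No single parameter can do so: the expander of Theorem 1.5 has one-way cost inversely proportional to $D$, whereas for $\ell_\infty^n$ the dependence is quadratic up to logarithmic factors [SS02, BBCKY17].

The endpoint $p=1/2$ is covered neither by our theorem nor by the examples of [KN19]. Does every sketchable metric embed into $\ell_{1/2}$ with constant distortion?

Theorem 1.4 also leaves two models open. For interactive protocols, Lemma 4.2 reduces the information cost on near pairs by a factor $K$, and we do not know whether the communication can be reduced as much. For streaming, we do not know whether the quadratic tradeoff of [BBCKY17] extends to all norms, up to polylogarithmic factors.
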